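\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\Res}{Res}
\let\Im\relax\DeclareMathOperator{\Im}{Im}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
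\newcommand{\kk}{\langle k\rangle}

\title{On the completeness property of resonant states\\
for multidimensional Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the resonant states, also called quasinormal modes, of the equation
\[
 -\Delta u+V(x)u=k^2u,\qquad x\in\bR^d,\quad d\ge2,
\]
where the bounded potential $V$ vanishes outside a bounded Lipschitz open set $D$. Whether these states are complete in $L^2(D)$ is the multidimensional form of Regge's problem. We answer it affirmatively for every $d$, every $D$ and almost every potential. More precisely, after an arbitrarily small smooth random perturbation near $\partial D$, any potential almost surely has two-fold complete resonant states. For complex potentials exceptions exist even when $|V|=1$ on $D$.

The proof rests on a power or quasi-power bound for the truncated resolvent on the non-physical sheets. For odd $d$ this bound also shows that the resonance expansion of waves converges inside $D$, and that the number of resonances of modulus less than $r$ is comparable to $r^d$.
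\end{abstract}

\tableofcontents

\section{Introduction}

Let $D\subset\bR^d$, $d\ge2$, be a nonempty bounded open set with Lipschitz boundary. We consider in $L^2(\bR^d)$ the operator
\begin{equation}\label{eq:L}
 L_V=-\Delta+V,\qquad V\in L^\infty(D),
\end{equation}
where $V$ may be complex and is extended by zero. The truncated resolvent
\begin{equation}\label{eq:G}
 G_V(k)=\one_D(L_V-k^2)^{-1}\one_D:\ L^2(D)\to H^1(D)
\end{equation}
is defined for large $\Im k$. It continues meromorphically to the Riemann surface $\Lambda$ of $\log k$, and for odd $d$ it is meromorphic in $\bC$. Its poles are the \emph{resonances}; we include those that come from eigenvalues.

A resonance $k_0$, a polynomial $p$ and a function $g\in L^2(D)$ give an \emph{elementary solution}
\begin{equation}\label{eq:w}
 w(t)=\Res_{k=k_0}e^{-ikt}p(k)G_V(k)g
\end{equation}
of the equation $w''-\Delta w+Vw=0$ in $D$. The functions $w(0)$ are the (generalized) \emph{resonant states}. At a simple pole they are restrictions to $D$ of outgoing solutions of $-\Delta u+Vu=k_0^2u$. We call the resonant states \emph{two-fold complete} if the pairs $(w(0),w'(0))$ span a dense subspace of $H^1(D)\times L^2(D)$. This implies their completeness in $L^2(D)$.

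In dimension one the problem goes back to T.~Regge~\cite{Reg58}. Two-fold completeness for it was studied by B.L.~Kogan~\cite{Kog71}, A.A.~Shkalikov~\cite{Shk01} and others. In optics, completeness was established for one-dimensional cavities~\cite{LLY94} and for dielectric spheres~\cite{LP96}. For bodies of general shape it is the working hypothesis behind resonant state expansions; see~\cite{MLZ10} and the reviews~\cite{Lal18,Sau22}. To our knowledge, for $d\ge2$ it has been proved only when the variables separate.

The difficulty is that the radiation condition is \emph{degenerate}: the operator $L_0$ has no resonances on $\Lambda$. So completeness is not inherited from an unperturbed problem and must be produced by $V$. Moreover, the general bounds for $G_V$ outside the physical half-plane are exponential, of order at least $d$. This is far too weak for theorems of Keldysh type.

A one-dimensional analogue appears in the work of A.A.~Lunyov and M.M.~Malamud~\cite{LM23} on Dirac type systems with degenerate boundary conditions. Among the problems treated there is
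\begin{equation}\label{eq:Dirac}
 -iB^{-1}y'+\begin{pmatrix}0&Q_{12}\\Q_{21}&0\end{pmatrix}y=\lambda y,
 \qquad y_1(0)=y_2(1)=0,
\end{equation}
with $B=\diag(b_1,b_2)$, $b_1<0<b_2$. For $k=-\lambda$ these boundary conditions are exactly the radiation conditions.

\begin{theorem}[Corollary 7.13 in~\cite{LM23}]\label{th:LM}
If $Q_{12},Q_{21}\in W_1^n[0,1]$ and $Q_{12}^{(i)}(0)Q_{21}^{(j)}(1)\ne0$ for some $i,j$ with $i+j\le n-2$, then problem~\eqref{eq:Dirac} has a complete system of root vectors.
\end{theorem}

The idea of~\cite{LM23} is that the potential near the boundary repairs a degenerate problem at the cost of a power of the spectral parameter, and that such a loss is harmless in a Phragm\'en--Lindel\"of argument. The power estimate is obtained there for the characteristic determinant, from a Riccati equation in $x$. For $d\ge2$ we follow this scheme in its last step, from a bound to completeness. A non-vanishing condition at the boundary is no longer sufficient (Remark~\ref{rem:Chr}). For the bound itself we use bilinear symmetry and a Riccati equation in a coupling constant, and average over the coupling constants.

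Fix $V_0\in L^\infty(D)$, numbers $\varepsilon,\rho,\beta>0$ and $\gamma\in[1,2)$, and a function $\psi\in C_c^\infty((0,1)^d)$ with $0\le\psi\le1$, $\psi\not\equiv0$. Put
\[
 D_\rho=\{x\in D:\dist(x,\partial D)<\rho\}.
\]
Let $\cQ_\ell$ be the set of dyadic cubes $Q=2^{-\ell}(m+(0,1)^d)$, $m\in\mathbb Z^d$, contained in $D_\rho$, and let $\psi_Q(x)=\psi(2^\ell x-m)$. Define
\begin{equation}\label{eq:V}
 V_\omega=V_0+\sum_{\ell\ge1}a_\ell\sum_{Q\in\cQ_\ell}\omega_Q\psi_Q,
 \qquad a_\ell=\varepsilon e^{-\beta\ell^\gamma},
\end{equation}
where the $\omega_Q$ are independent and uniformly distributed on $[-1,1]$. The perturbation $V_\omega-V_0$ is real and supported in $\overline{D_\rho}$. If $\gamma>1$, it is $O(\varepsilon)$ in every space $C^n(\bR^d)$, uniformly in $\omega$. If $\gamma=1$, this holds for $n<\beta/\log2$.

Our main result is the following.

\begin{theorem}\label{th:main}
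For every $d\ge2$, every $D$ and every choice of the data in~\eqref{eq:V}, the resonant states of $L_{V_\omega}$ are almost surely two-fold complete.
\end{theorem}

Completeness is therefore also generic in the sense of Baire, for real or complex and for bounded or smooth potentials (Corollary~\ref{cor:Baire}). An analogue for a random refractive index is Theorem~\ref{th:index}. These results do not decide the question for a prescribed potential, such as $V=\one_D$ with $D$ of general shape.

The estimate behind Theorem~\ref{th:main} is stated in terms of
\[
 \kk=3+|k|+|\log k|,\qquad \Phi(k)=\exp\bigl((\log\kk)^\gamma\bigr),\qquad k\in\Lambda .
\]
Note that $\Phi(k)\ge\kk$, with equality for $\gamma=1$. We write $\|\cdot\|$ for the norm of $L^2(D)$ and of operators in it. Under an integral or an expectation we set $\|G_V(k)\|=0$ when $k$ is a resonance.

\begin{theorem}\label{th:moment}
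There is a constant $C$ such that
\begin{equation}\label{eq:moment}
 \bE\,\|G_{V_\omega}(k)\|^{1/4}\le\Phi(k)^C,\qquad k\in\Lambda .
\end{equation}
\end{theorem}

For odd $d$ more can be said. Let $\cS(t)=\sin(t\sqrt{L_V})/\sqrt{L_V}$ be the wave propagator and $\widehat\phi(k)=\int e^{-ikt}\phi(t)\,dt$. Let $n_V(r)$ be the number of resonances in $|k|<r$, counted with multiplicity.

\begin{theorem}\label{th:odd}
Let $d$ be odd. Almost surely $V=V_\omega$ has the following properties.

\textbf{(i)} There are radii $r_j\in[j,j+1]$ such that, in the operator norm,
\begin{equation}\label{eq:wave}
 \int_0^\infty\phi(t)\,\one_D\cS(t)\one_D\,dt
 =-i\lim_{j\to\infty}\sum_{|k_0|<r_j}\Res_{k=k_0}\widehat\phi(k)G_V(k)
\end{equation}
for every $\phi\in C_c^\infty(0,\infty)$ that belongs to a Gevrey class. If $\gamma=1$, this holds for every $\phi\in C_c^\infty(0,\infty)$.

\textbf{(ii)} $\liminf_{r\to\infty}r^{-d}n_V(r)\ge c_d|D|$, where $c_d>0$ depends only on $d$.
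\end{theorem}

The usual resonance expansion~\cite[\S3.2]{DZ19} is only asymptotic as $t\to\infty$, whereas~\eqref{eq:wave} is an identity on the whole half-line $t>0$. Part (ii) is compared with earlier lower bounds in Remark~\ref{rem:count}.

Section~\ref{sec:prelim} collects deterministic estimates. Section~\ref{sec:det} contains an abstract bound for symmetric operators with random coupling constants, from which Theorem~\ref{th:moment} is derived in Section~\ref{sec:res}. The completeness theorems are proved in Section~\ref{sec:compl}, and Theorem~\ref{th:odd} in Section~\ref{sec:odd}.

\section{Preliminaries}\label{sec:prelim}

In this section the constants $C,c>0$ depend only on $D$, $\rho$, $\psi$ and an upper bound for $\|V\|_\infty$. Since $\kk\ge3$, constant factors can be absorbed into powers of $\kk$.

Put $A(k)=G_0(k)$. This compact operator is holomorphic on $\Lambda$ and has the symmetric kernel
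\begin{equation}\label{eq:kernel}
 R(k;x-y)=\frac i4\Bigl(\frac k{2\pi|x-y|}\Bigr)^{\nu}H^{(1)}_\nu(k|x-y|),
 \qquad \nu=\frac d2-1 .
\end{equation}
In particular, $(-\Delta-k^2)A(k)f=f$ in $D$. The resolvent identity and the analytic Fredholm theorem give
\begin{equation}\label{eq:LS}
 G_V=(I+AV)^{-1}A=A(I-VG_V),\qquad (I+AV)^{-1}=I-G_VV .
\end{equation}
Thus the resonances form the discrete set on which $I+A(k)V$ is not invertible.

Let $\Pi_\ell$ be the orthogonal projection in $L^2(D)$ onto the span of the indicators of all dyadic cubes of side $2^{-\ell}$ contained in $D$. Its rank is at most $C2^{d\ell}$.

\begin{lemma}\label{lem:approx}
For $u\in H^1(D)$ and for a polynomial $p$ of degree at most $n$, $n\ge1$,
\begin{equation}\label{eq:approx}
 \|u-\Pi_\ell u\|\le C2^{-\ell/2}\|u\|_{H^1(D)},\qquad
 \|p\|_{H^1(D)}\le Cn^{d+2}\|p\| .
\end{equation}
\end{lemma}

\begin{proof}
On each cube contained in $D$ use the Poincar\'e inequality. Up to a null set, the rest of $D$ lies in $D_h$ with $h=2\sqrt d\,2^{-\ell}$. There we use the standard bound $\|u\|^2_{L^2(D_h)}\le Ch\|u\|^2_{H^1(D)}$ for Lipschitz sets. This proves the first inequality.

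Every point of $\overline D$ is the vertex of a cone of fixed size contained in $\overline D$. Markov's inequality on $d$ independent segments of this cone gives $\sup_D|\nabla p|\le Cn^2\sup_D|p|$. In the cone at a maximum point we then have $|p|\ge\frac12\sup_D|p|$ on a set of measure at least $cn^{-2d}$. Hence $\sup_D|p|\le Cn^d\|p\|$, and the second inequality follows.
\end{proof}

The norm of $A(k)$ may be exponentially large. The next lemma shows that its large part is smooth and has moderate rank.

\begin{lemma}\label{lem:free}
For all $k\in\Lambda$ we have $\|A(k)\|\le\kk^Ce^{C|k|}$ and
\begin{equation}\label{eq:H1}
 \|A(k)f\|_{H^1(D)}\le\kk^C\bigl(\|f\|+\|A(k)f\|\bigr),\qquad f\in L^2(D).
\end{equation}
Moreover, for every $\eta\in(0,1)$ there is a decomposition $A(k)=A_0+A_1$ with
\begin{equation}\label{eq:split}
 \|A_0\|\le\eta,\qquad \rank A_1\le(\kk/\eta)^C,\qquad \|A_1\|\le e^{C\kk}.
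\end{equation}
\end{lemma}

\begin{proof}
Write $k=e^{i\pi m}k'$ with $m\in\mathbb Z$ and $0\le\arg k'<\pi$. By the continuation formulas for Hankel functions, $R(k;x)-R(k';x)$ is a multiple of $(k'/|x|)^\nu J_\nu(k'|x|)$. Explicitly,
\begin{equation}\label{eq:cont}
 R(k;x)=R(k';x)+c_m(k')^{d-2}\int_{S^{d-1}}e^{ik'\sigma\cdot x}\,d\sigma,
 \qquad |c_m|\le C|m|\le C\kk .
\end{equation}
Here $c_m$ is proportional to $m$ for even $d$, and depends only on the parity of $m$ for odd $d$.

For $0\le\arg z\le\pi$ one has $|z^\mu H_\mu^{(1)}(z)|\le C_\mu(1+|z|)^\mu$ if $\mu>0$, and $|H_0^{(1)}(z)|\le C(1+|\log|z||)$. Therefore
\[
 |R(k';x)|+|\nabla R(k';x)|\le\kk^C|x|^{1-d},\qquad |x|\le\diam D .
\]
In~\eqref{eq:cont} replace the exponential by its Taylor polynomial of degree $n=\lceil3|k|\diam D\rceil+1$. For $|z|\le n/3$ we have $\sum_{j\ge n}|z|^j/j!\le\sum_j(e/3)^j\le C$. So the error in the kernel and its gradient are at most $\kk^C$. By Schur's test, $A(k)=A'+A''$, where
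\[
 \|A'\|_{L^2(D)\to H^1(D)}\le\kk^C,\qquad \|A''\|\le\kk^Ce^{C|k|},
\]
and the range of $A''$ consists of polynomials of degree at most $n$. This gives the bound for $\|A(k)\|$.

By Lemma~\ref{lem:approx}, $\|A''f\|_{H^1(D)}\le\kk^C\|A(k)f-A'f\|$, which proves~\eqref{eq:H1}. To get~\eqref{eq:split}, put $A_0=(I-\Pi_\ell)A'$ and $A_1=\Pi_\ell A'+A''$, where $2^\ell$ is comparable to a sufficiently large fixed power of $\kk/\eta$.
\end{proof}

Next we show that a solution is controlled by its values near the boundary, with a power loss in $k$.

\begin{lemma}\label{lem:layer}
If $u\in H^1(D)$ and $(-\Delta+V-k^2)u=g\in L^2(D)$ in $D$, then
\begin{equation}\label{eq:layer}
 \|u\|\le C\|g\|+C\kk\,\|u\|_{L^2(D_{\rho/2})}.
\end{equation}
\end{lemma}

\begin{proof}
We first prove that for $v\in H^2(\bR^d)$ with compact support in $D$,
\begin{equation}\label{eq:Carl}
 \|v\|\le C\|(-\Delta+V-k^2)v\| .
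\end{equation}
Let $b=\diam D$. If $f\in H^1(\bR)$ is supported in an interval of length $b$ and $z\in\bC$, then in the norm of $L^2(\bR)$
\[
 \|f'-zf\|^2=\|f'-i(\Im z)f\|^2+(\Re z)^2\|f\|^2\ge\bigl(b^{-2}+(\Re z)^2\bigr)\|f\|^2 .
\]
Let $\tau>0$. After the Fourier transform in $x_2,\dots,x_d$, the operator $e^{\tau x_1}(\Delta+k^2)e^{-\tau x_1}$ becomes $(\partial_1-\tau-\mu)(\partial_1-\tau+\mu)$, where $\mu^2=|\xi'|^2-k^2$ and $\Re\mu\ge0$. Two applications of the last inequality give
\[
 \|e^{\tau x_1}(\Delta+k^2)v\|\ge\tau b^{-1}\|e^{\tau x_1}v\| .
\]
The choice $\tau=b(1+\|V\|_\infty)$ proves~\eqref{eq:Carl}.

Take $\chi\in C_c^\infty(D)$ equal to $1$ near $D\setminus D_{\rho/2}$. By interior regularity,~\eqref{eq:Carl} applies to $v=\chi u$ and gives $\|\chi u\|\le C\|g\|+C\|[\Delta,\chi]u\|$. The set $\supp\nabla\chi$ is a compact subset of $D_{\rho/2}$. By Caccioppoli's inequality, the $L^2$ norm of $\nabla u$ on this set is bounded by the right-hand side of~\eqref{eq:layer}. Since $1-\chi$ vanishes on $D\setminus D_{\rho/2}$, the lemma follows.
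\end{proof}

The last lemma says that the functions $\psi_Q$ detect the complex square $u^2$.

\begin{lemma}\label{lem:square}
Let $\sqrt d\,2^{-\ell}<\rho/2$. If $u\in H^1(D)$ and $\|u\|=1$, then
\[
 \sum_{Q\in\cQ_\ell}\Bigl|\int\psi_Qu^2\,dx\Bigr|
 \ge c\|u\|^2_{L^2(D_{\rho/2})}-C2^{-\ell/2}\|u\|_{H^1(D)} .
\]
\end{lemma}

\begin{proof}
Put $v=\Pi_\ell u$ and $c=\int\psi\,dx$. A dyadic cube of side $2^{-\ell}$ that lies in $D$ and meets $D_{\rho/2}$ belongs to $\cQ_\ell$. Since $v$ is constant on each cube,
\[
 \sum_{Q\in\cQ_\ell}\Bigl|\int\psi_Qv^2\,dx\Bigr|
 =c\sum_{Q\in\cQ_\ell}\int_Q|v|^2\,dx\ge c\int_{D_{\rho/2}}|v|^2\,dx .
\]
Replacing $v$ by $u$ changes each of the two outer expressions by at most $\|u^2-v^2\|_{L^1(D)}\le2\|u-v\|$. Now apply Lemma~\ref{lem:approx}.
\end{proof}

\section{The characteristic determinant and the Riccati equation}\label{sec:det}

In this section all constants are absolute. We begin with a local form of the classical lemma on the logarithmic derivative.

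\begin{lemma}\label{lem:log}
Let $F$ be a holomorphic function in $|t|<6$ with values in a Banach space, and let $P\ge1$. Suppose that $\|F\|\le e^P$ everywhere and that $\|F(t_0)\|\ge e^{-P}$ for some $t_0\in[-1,1]$. Then for every $M>0$
\[
 \bigl|\{t\in[-1,1]:\|F'(t)\|>M\|F(t)\|\}\bigr|\le CPM^{-1/2}.
\]
\end{lemma}

\begin{proof}
We may assume that $M\ge e$. The function $v=P-\log\|F\|$ is nonnegative and superharmonic, and $v(t_0)\le2P$. In the disc $|t|<5$ it is the sum of a Green potential and a nonnegative harmonic function. Let $\mu$ be the restriction of its Riesz measure to $|\zeta|\le3$. Evaluation at $t_0$ shows that the mass of $\mu$ is at most $CP$.

The Green function equals $\log(|25-t\bar\zeta|/5)-\log|t-\zeta|$, and its first term is positive for $|t|,|\zeta|\le3$. Hence
\[
 v(t)=h(t)-\int\log|t-\zeta|\,d\mu(\zeta),\qquad |t|<3,
\]
where $h\ge0$ is harmonic and $h(t_0)\le CP$. By Harnack's inequality, $|\nabla h|\le CP$ for $|t|\le2$.

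Put $r=e/M\le1$. If $t\in[-1,1]$ is not one of the finitely many zeros of $F$ and $|z-t|\le r$, then
\[
 \log\frac{\|F(z)\|}{\|F(t)\|}\le b(t):=CPr+\int\log\Bigl(1+\frac r{|t-\zeta|}\Bigr)d\mu(\zeta).
\]
Since $\log(1+x)\le\sqrt x$, we have $\int_{-1}^1b\,dt\le CP\sqrt r$. So $b\le1$ outside a set of measure $CP\sqrt r$. Where $b(t)\le1$, Cauchy's estimate gives $\|F'(t)\|\le(e/r)\|F(t)\|=M\|F(t)\|$.
\end{proof}

Now let $A$ be any compact operator in $L^2(D)$ that is \emph{symmetric} in the bilinear sense, $\int(Af)g\,dx=\int f(Ag)\,dx$. Let $W_0,e_1,\dots,e_J\in L^\infty(D)$ be complex functions. Put
\[
 W_\omega=W_0+\sum_{j=1}^J\omega_je_j,\qquad G_\omega=(I+AW_\omega)^{-1}A .
\]
We call $\omega$ \emph{regular} if the inverse exists. At regular points $G_\omega=A(I+W_\omega A)^{-1}$ is symmetric and satisfies the Riccati equation
\begin{equation}\label{eq:Riccati}
 \frac{\partial G_\omega}{\partial\omega_j}=-G_\omega e_jG_\omega .
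\end{equation}
We impose two conditions, with numbers $1\le K\le N$ and $0<\delta\le1$.

\begin{itemize}
\item[(A)] $\|W_\omega\|_\infty\le K$ for all $\omega\in[-1,1]^J$, and $A=A_0+A_1$ with $\|A_0\|\le1/(14K)$, $\rank A_1\le N$, $\|A_1\|\le e^N$.
\item[(B)] If $\omega\in[-1,1]^J$, $\|u\|=1$, $\|g\|\le\delta$ and $u=A(g-W_\omega u)$, then $|\int e_ju^2\,dx|\ge\delta$ for some $j$.
\end{itemize}

Condition (A) implies $\|e_j\|_\infty\le K$. Suppose that one coordinate of $\omega$ ranges over the complex disc $|t|<6$ and the others lie in $[-1,1]$. Then $\|W_\omega\|_\infty\le7K$ and $\|A_0W_\omega\|\le1/2$. For such $\omega$ we define the \emph{characteristic determinant}
\[
 \Theta(\omega)=\det(I+T_\omega),\qquad T_\omega=(I+A_0W_\omega)^{-1}A_1W_\omega .
\]
It is holomorphic in $t$. Since $I+AW_\omega=(I+A_0W_\omega)(I+T_\omega)$, it vanishes exactly at the points that are not regular.

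\begin{lemma}\label{lem:det}
Assume (A). At all regular points $\omega$ of the kind just described,
\begin{equation}\label{eq:upper}
 |\Theta(\omega)|\le e^{CN^2},\qquad \|\Theta(\omega)G_\omega\|\le e^{CN^2}.
\end{equation}
At all regular points of $[-1,1]^J$,
\begin{equation}\label{eq:lower}
 |\Theta(\omega)|\ge(4+2K\|G_\omega\|)^{-N}.
\end{equation}
\end{lemma}

\begin{proof}
Let $T$ have rank at most $N$. Then $|\det(I+T)|\le(1+\|T\|)^N$, and the same bound holds for $\|\det(I+T)(I+T)^{-1}\|$ when the inverse exists~\cite[Ch.~IV, \S1 and Ch.~V, \S5]{GK69}. We have $\|T_\omega\|\le e^{CN}$ and $G_\omega=(I+T_\omega)^{-1}(I+A_0W_\omega)^{-1}A$. This gives~\eqref{eq:upper}.

Further, $(I+T_\omega)^{-1}=(I-G_\omega W_\omega)(I+A_0W_\omega)$. Thus $(I+T_\omega)^{-1}-I$ has rank at most $N$ and norm at most $3+2K\|G_\omega\|$. Since $\det(I+T_\omega)^{-1}=1/\Theta(\omega)$, we obtain~\eqref{eq:lower}.
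\end{proof}

\begin{theorem}\label{th:abstract}
Assume (A) and (B), and let $\omega$ be uniformly distributed on $[-1,1]^J$. Then
\[
 \bE\bigl(\|G_\omega\|^{1/4}\,\one_{\{\omega\text{ regular}\}}\bigr)\le CJN^2\delta^{-1/2}.
\]
\end{theorem}

\begin{proof}
\textbf{(i)} We first show that a large norm forces a large logarithmic derivative. Let $\omega$ be regular, $G=G_\omega$ and $s=\|G\|\ge1/\delta$.

By symmetry, the antilinear map $Xv=G\bar v$ satisfies $X^2=GG^*$. By compactness there is $v\ne0$ with $X^2v=s^2v$. Put $u=Xv+sv$ if this vector is nonzero, and $u=iv$ otherwise. In both cases $Xu=su$. After normalization,
\[
 G\bar u=su,\qquad\|u\|=1 .
\]
Then $u=A(g-W_\omega u)$ with $g=\bar u/s$, and $\|g\|\le\delta$. By (B) and symmetry, for some $j$
\[
 \|Ge_jG\|\ge\Bigl|\int\bar u\,Ge_jG\bar u\,dx\Bigr|=s^2\Bigl|\int e_ju^2\,dx\Bigr|\ge\delta s^2 .
\]
In view of~\eqref{eq:Riccati}, this means that
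\begin{equation}\label{eq:big}
 \|\partial G_\omega/\partial\omega_j\|\ge\delta\|G_\omega\|^2 .
\end{equation}

\textbf{(ii)} For $S\ge1/\delta$, let $E_{j,S}$ be the Borel set of regular $\omega\in[-1,1]^J$ that satisfy~\eqref{eq:big} and $S\le\|G_\omega\|<2S$. Fix all coordinates except $t=\omega_j$, and suppose that the corresponding section of $E_{j,S}$ contains a point $t_0$.

Then $\Theta\not\equiv0$ in $t$, and by~\eqref{eq:upper} the function $\Theta G$ extends holomorphically to $|t|<6$. By~\eqref{eq:upper}, and by~\eqref{eq:lower} at $t_0$, both $\Theta$ and $\Theta G$ satisfy the hypotheses of Lemma~\ref{lem:log} with $P=CN^2\log(2S)$. At every point of the section,
\[
 \delta S\le\frac{\|G'\|}{\|G\|}\le\frac{\|(\Theta G)'\|}{\|\Theta G\|}+\frac{|\Theta'|}{|\Theta|}.
\]
Lemma~\ref{lem:log} with $M=\delta S/3$ shows that the section has measure at most $CP(\delta S)^{-1/2}$. By Fubini's theorem and step (i),
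\[
 \bP\{\omega\text{ regular},\ S\le\|G_\omega\|<2S\}\le CJN^2(\delta S)^{-1/2}\log(2S).
\]
Multiply by $(2S)^{1/4}$ and sum over $S=2^m/\delta$, $m\ge0$. The result is at most $CJN^2\delta^{-1/2}$. The set where $\|G_\omega\|<1/\delta$ contributes at most $\delta^{-1/4}$.
\end{proof}

\begin{remark}
The use of bilinear symmetry to lift small singular values by a multiplicative perturbation is due to J.~Sj\"ostrand~\cite{Sj09}, who applied it to the counting of resonances in~\cite{Sj14}. The vector $u$ in step (i) is the usual Takagi vector. Fractional moments of random resolvents come from localization theory~\cite{AM93,AENSS06}, where self-adjointness or dissipativity is used. Theorem~\ref{th:abstract} needs neither, and it depends on $\|A\|$ only logarithmically. This is why it applies on the non-physical sheets.
\end{remark}

\section{Estimate of the resolvent on the non-physical sheets}\label{sec:res}

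Here the constants depend on $D$ and on the data in~\eqref{eq:V}, but not on $k$ or $\omega$.

\begin{proof}[Proof of Theorem~\ref{th:moment}]
Fix $k\in\Lambda$ and put $A=A(k)$, $K=1+\sup_\omega\|V_\omega\|_\infty$. Suppose that, for some $\omega$,
\[
 u=A(g-V_\omega u),\qquad\|u\|=1,\qquad\|g\|\le c_0,
\]
where $c_0>0$ is a small constant. Then $(-\Delta+V_\omega-k^2)u=g$ in $D$. By~\eqref{eq:H1} and~\eqref{eq:layer},
\begin{equation}\label{eq:two}
 \|u\|_{H^1(D)}\le\kk^C,\qquad\|u\|^2_{L^2(D_{\rho/2})}\ge\kk^{-C}.
\end{equation}
Put $\ell=\lceil C_1\log\kk\rceil$. If the constant $C_1$ is large enough, Lemma~\ref{lem:square} and~\eqref{eq:two} give
\[
 \sum_{Q\in\cQ_\ell}\Bigl|\int\psi_Qu^2\,dx\Bigr|\ge\kk^{-C}.
\]
The number $J$ of cubes in $\cQ_\ell$ is at most $\kk^C$, and $a_\ell\ge\Phi(k)^{-C}$. So one of the functions $e_Q=a_\ell\psi_Q$, $Q\in\cQ_\ell$, satisfies $|\int e_Qu^2\,dx|\ge\Phi(k)^{-C}$.

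Now fix all the random variables except $\omega_Q$, $Q\in\cQ_\ell$. We have just verified (B) with $\delta=\Phi(k)^{-C}$, where $C$ is so large that $\delta\le c_0$. Lemma~\ref{lem:free} with $\eta=1/(14K)$ gives (A) with $N=\kk^C$. By~\eqref{eq:LS} and Theorem~\ref{th:abstract}, the conditional expectation of $\|G_{V_\omega}(k)\|^{1/4}$ is at most $\Phi(k)^C$. The bound is uniform in the fixed variables, so~\eqref{eq:moment} follows.
\end{proof}

\begin{corollary}\label{cor:int}
There is $b>0$ such that $V=V_\omega$ almost surely satisfies
\begin{equation}\label{eq:int}
 \int_{\bC}\|G_V(e^\zeta)\|^{1/4}\,\Phi(e^\zeta)^{-b}\,dm(\zeta)<\infty .
\end{equation}
Here $m$ is planar Lebesgue measure, and $e^\zeta$ is the point of $\Lambda$ with logarithm $\zeta$.
\end{corollary}

\begin{proof}
The map $\omega\mapsto V_\omega\in L^\infty(D)$ is continuous in the product topology. So the integrand, as a function of $(\omega,\zeta)$, is continuous on an open set and zero outside it. Take $b=C+3$ with $C$ from~\eqref{eq:moment}. Since $\Phi(e^\zeta)\ge3+|\zeta|$, Tonelli's theorem shows that the integral has finite expectation.
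\end{proof}

\section{General completeness results}\label{sec:compl}

The next statement is deterministic. It plays the part of the abstract completeness theorem~\cite[Theorem 2.5]{LM23}, with an integral bound in place of bounds on rays.

\begin{theorem}\label{th:crit}
Let $V\in L^\infty(D)$ satisfy~\eqref{eq:int} for some $b>0$ and $\gamma\in[1,2)$. Then the resonant states of $L_V$ are two-fold complete.
\end{theorem}

\begin{proof}
Let $f_0$ and $f_1$ be bounded linear functionals on $H^1(D)$ and $L^2(D)$ such that $f_0(w(0))+f_1(w'(0))=0$ for all solutions~\eqref{eq:w}. We must show that $f_0=f_1=0$. Fix $g\in L^2(D)$ and put
\[
 z(k)=f_0\bigl(G_V(k)g\bigr)-ikf_1\bigl(G_V(k)g\bigr).
\]
For every polynomial $p$, all residues of $pz$ vanish. Hence $z$ is holomorphic on $\Lambda$. Below the constants may depend on $V,b,f_0,f_1$ and $g$.

\textbf{(i)} By~\eqref{eq:LS} and~\eqref{eq:H1}, $|z(k)|\le\kk^C(1+\|G_V(k)\|)$ away from the resonances. The function $|z(e^\zeta)|^{1/4}$ is subharmonic in $\bC$, and $\langle e^\zeta\rangle$ changes by a bounded factor on any disc of radius $1$. The mean value inequality and~\eqref{eq:int} give
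\begin{equation}\label{eq:z}
 |z(k)|\le\Phi(k)^C,\qquad k\in\Lambda .
\end{equation}

\textbf{(ii)} Let $\kappa>0$, $\kappa^2\ge2\|V\|_\infty+2$. The bilinear form
\[
 q_\kappa(u,v)=\int_{\bR^d}\bigl(\nabla u\cdot\nabla v+(V+\kappa^2)uv\bigr)dx
\]
satisfies
\begin{equation}\label{eq:coerc}
 \Re q_\kappa(v,\bar v)\ge\int_{\bR^d}\Bigl(|\nabla v|^2+\frac{\kappa^2}2|v|^2\Bigr)dx .
\end{equation}
Therefore $\|G_V(i\kappa)g\|=O(\kappa^{-2})$ and $\|G_V(i\kappa)g\|_{H^1(D)}=O(\kappa^{-1})$. So $z(i\kappa)\to0$ as $\kappa\to\infty$.

\textbf{(iii)} The entire function $Z(\zeta)=z(e^{\zeta+i\pi/2})$ tends to zero along the positive real axis. By~\eqref{eq:z},
\[
 |Z(\zeta)|\le Ce^{|\zeta|^{1/4}}\quad(\Re\zeta\le0),\qquad
 |Z(\zeta)|\le Ce^{C|\zeta|^\gamma}\quad(\Re\zeta\ge0).
\]
The function $Z(\zeta)\exp(-2\zeta^{1/4})$ is bounded on the sides of both quadrants of the right half-plane. Since $\gamma<2$, the Phragm\'en--Lindel\"of principle shows that it is bounded in these quadrants. Thus $Z$ has order at most $1/4$. An entire function of order less than $1/2$ that is bounded on a ray is constant. Hence $z\equiv0$ for every $g$.

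\textbf{(iv)} It follows that the functional $f=f_0+\kappa f_1$ on $H^1(D)$ vanishes on the range of $G_V(i\kappa)$. By~\eqref{eq:coerc} and the Lax--Milgram theorem, there is $u\in H^1(\bR^d)$ with
\[
 q_\kappa(u,v)=f(v|_D),\qquad v\in H^1(\bR^d).
\]
Taking $v=(L_V+\kappa^2)^{-1}g$, we get $\int_Dug\,dx=0$ for all $g\in L^2(D)$. So $u=0$ in $D$. Taking $v=\bar u$, we get $u=0$ everywhere. Every function in $H^1(D)$ extends to $H^1(\bR^d)$, and therefore $f=0$. This holds for all large $\kappa$, so $f_0=f_1=0$.
\end{proof}

Theorem~\ref{th:main} follows from Corollary~\ref{cor:int} and Theorem~\ref{th:crit}.

\begin{corollary}\label{cor:Baire}
Let $\mathcal X$ be $L^\infty(D)$ or the Fr\'echet space $\{V\in C^\infty(\bR^d):\supp V\subset\overline D\}$, with real or complex values. The potentials with two-fold complete resonant states form a dense $G_\delta$ subset of $\mathcal X$.
\end{corollary}

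\begin{proof}
Density follows from Theorem~\ref{th:main} with $V_0\in\mathcal X$, $\gamma=3/2$ and $\varepsilon\to0$.

Fix $h\in H^1(D)\times L^2(D)$ and $n\ge1$. Let $\mathcal O_{h,n}$ be the set of $V$ for which some finite sum of pairs $(w(0),w'(0))$ lies at distance less than $1/n$ from $h$. Such a sum is a sum of integrals over circles free of resonances. By~\eqref{eq:LS}, these integrals depend continuously on $V\in L^\infty(D)$, and for nearby potentials they are again finite sums of such pairs. So $\mathcal O_{h,n}$ is open. It remains to intersect these sets over all $n$ and over a countable dense set of $h$.
\end{proof}

\begin{remark}\label{rem:Chr}
Let us compare these results with Theorem~\ref{th:LM}, which covers all smooth complex potentials whose entries do not vanish at the endpoints. Let $d\ge3$, and let $(r,\vartheta,x')$ be cylindrical coordinates. T.~Christiansen~\cite{Chr06} proved that a bounded compactly supported potential $e^{i\vartheta}V_1(r)V_2(x')$ has no resonances. This applies to $V=e^{i\vartheta}\one_D$ with $D=\{1<r<2,\ |x'|<1\}$. That potential is analytic on $\overline D$ and has modulus one there. So the literal analogue of Theorem~\ref{th:LM} is false, and an exceptional set is unavoidable even among potentials that vanish nowhere on $\overline D$. We do not know whether there is a real exception of this kind.
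\end{remark}

The method also applies to the scalar model of a dielectric body, in which the spectral parameter multiplies the coefficient.

\begin{theorem}\label{th:index}
In~\eqref{eq:V} let $V_0$ be real and $\rho>2\diam D$. Suppose that $n_\omega=1+V_\omega\ge n_0$ for all $\omega$, with a constant $n_0>0$. Define the resonant states by~\eqref{eq:w}, with $G_V$ replaced by the continuation of $G(k)=\one_D(-\Delta-k^2n_\omega)^{-1}\one_D$. Then they are almost surely two-fold complete.
\end{theorem}

\begin{proof}
Formulas~\eqref{eq:LS} hold with $V$ replaced by $W=-k^2V_\omega$. For $k=i\kappa$ the operator $I+AW$ is invertible, because $-\Delta+\kappa^2n_\omega$ is positive definite. So $G$ is meromorphic on $\Lambda$.

We check~\eqref{eq:moment} for $G$. For $|k|\le1$, Lemma~\ref{lem:free} gives $\|A(k)\|\le\kk^C$. Hence there is $C_2>0$ such that $|k|^2\le\kk^{-C_2}$ implies $\|AW\|\le1/2$ and $\|G(k)\|\le\kk^C$ for all $\omega$.

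For the remaining $k$ we repeat the proof of Theorem~\ref{th:moment}, with $K=C\kk^2$ and $e_Q=-k^2a_\ell\psi_Q$. The first inequality in~\eqref{eq:two} again follows from~\eqref{eq:H1}. The second is trivial, since $D_{\rho/2}=D$. As $|k|^2>\kk^{-C_2}$, conditions (A) and (B) again hold with $N=\kk^C$ and $\delta=\Phi(k)^{-C}$. This proves~\eqref{eq:moment}, and so~\eqref{eq:int} holds almost surely.

The proof of Theorem~\ref{th:crit} now applies with $q_\kappa(u,v)=\int(\nabla u\cdot\nabla v+\kappa^2n_\omega uv)\,dx$, and with $n_0\kappa^2$ in place of $\kappa^2/2$ in~\eqref{eq:coerc}.
\end{proof}

\section{Refined results in odd dimensions}\label{sec:odd}

In this section $d$ is odd, $V\in L^\infty(D)$ is a fixed potential satisfying~\eqref{eq:int}, and the constants may depend on $V$. By Corollary~\ref{cor:int} it suffices to prove Theorem~\ref{th:odd} for such $V$. We use M.~Zworski's bound
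\begin{equation}\label{eq:Zw}
 n_V(r)\le Cr^d,\qquad r\ge1,
\end{equation}
which holds for all bounded compactly supported complex potentials (see~\cite{Zw89a} and~\cite[\S3.4]{DZ19}).

\begin{lemma}\label{lem:circles}
There are radii $r_j\in[j,j+1]$, $j\ge3$, such that the circles $|k|=r_j$ contain no resonances and
\[
 \max_{|k|=r_j}\|G_V(k)\|\le\exp\bigl(C(\log j)^\gamma\bigr).
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:Zw} we can choose $r_j$ so that the circle is at distance greater than $cj^{-d}$ from all resonances, with $0<c<1$. The function $\|G_V\|^{1/4}$ is subharmonic in the disc of radius $cj^{-d}$ about any point of the circle. By~\eqref{eq:int} and the substitution $k=e^\zeta$, $|\Im\zeta|\le2\pi$, its integral over this disc is at most $\exp(C(\log j)^\gamma)$. The mean value inequality gives the claim.
\end{proof}

A first consequence is a Mittag-Leffler expansion of the Green function.

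\begin{corollary}\label{cor:ML}
Let $\gamma=1$, and let $k$ and $k_*$ not be resonances. For all sufficiently large $n$, in the operator norm,
\[
 G_V(k)=P_n(k)+\lim_{j\to\infty}\sum_{|k_0|<r_j}\Res_{\mu=k_0}
 \Bigl(\frac{k-k_*}{\mu-k_*}\Bigr)^n\frac{G_V(\mu)}{k-\mu}.
\]
Here the sum is over resonances, and $P_n$ is the Taylor polynomial of $G_V$ at $k_*$ of degree $n-1$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:circles}, the integral over $|\mu|=r_j$ of the function under the residue sign tends to zero. Its residues at $k$ and $k_*$ add up to $P_n(k)-G_V(k)$.
\end{proof}

We turn to the wave equation. Put $\cC(t)=\cS'(t)$. The following facts are standard for bounded $V$. Waves propagate with speed at most one, $\cC(t+\tau)+\cC(t-\tau)=2\cC(t)\cC(\tau)$, and the norms of $\cS(t)$ and $\cC(t)$ in $L^2(\bR^d)$ are at most $Ce^{a|t|}$ for some $a>0$. Finally, $(L_V-k^2)^{-1}=\int_0^\infty e^{ikt}\cS(t)\,dt$ for $\Im k>a$.

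\begin{proposition}\label{prop:wave}
For all $\phi\in C_c^\infty(0,\infty)$ and all $j>a+3$,
\begin{multline}\label{eq:err}
 \Bigl\|\int\phi(t)\one_D\cS(t)\one_D\,dt+i\sum_{|k_0|<r_j}\Res_{k=k_0}\widehat\phi(k)G_V(k)\Bigr\|\\
 \le\exp\bigl(C(\log j)^\gamma\bigr)\,
 \sup\bigl\{|k^2\widehat\phi(k)|:\ |k|\ge r_j,\ \Im k\le a+1\bigr\}.
\end{multline}
\end{proposition}

\begin{proof}
By Fourier inversion,
\[
 \int\phi(t)\one_D\cS(t)\one_D\,dt=\frac1{2\pi}\int_{\Im k=a+1}\widehat\phi(k)G_V(k)\,dk .
\]
On this line $G_V$ is bounded, and all resonances lie below it. Replace the part of the line inside the circle $|k|=r_j$ by the arc of the circle below the line. This produces the sum of residues. Estimate the arc by Lemma~\ref{lem:circles}, and the two half-lines by the integrability of $|k|^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:odd}]
\textbf{(i)} In the half-plane $\Im k\le a+1$ the function $\widehat\phi$ decays faster than any power of $|k|$. If $\phi$ belongs to a Gevrey class, it is $O(\exp(-c|k|^\alpha))$ there for some $\alpha>0$. So in both cases of the theorem the right-hand side of~\eqref{eq:err} tends to zero.

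\textbf{(ii)} Let $r=r_j$, and let $\cR_r\subset L^2(D)$ be the span of the resonant states with $|k_0|<r$. By the definition of multiplicity~\cite[\S3.2]{DZ19}, $\dim\cR_r\le n_V(r)$. We construct an injective map from a large space into $\cR_r$.

Let $B$ be an open set with $\overline B\subset D$, and let $0<\tau<\min\{1,\dist(B,\partial D)\}$. Choose an even function $\theta\in C_c^\infty(-\tau,\tau)$ of Gevrey class $2$ with $0\le\theta\le1$ and $\theta(0)=1$. Then $|\widehat\theta(k)|\le C\exp(\tau|\Im k|-c|k|^{1/2})$. Put
\[
 \varphi(t)=\theta(t)\frac{\sin(rt/2)}{\pi t},\qquad\text{so that}\qquad
 \widehat\varphi(k)=\frac1{2\pi}\int_{-r/2}^{r/2}\widehat\theta(k-\xi)\,d\xi .
\]
It follows that
\begin{equation}\label{eq:phi}
 |\widehat\varphi(k)|\le C|k|\,e^{\tau|\Im k|-c|k|^{1/2}}\quad(|k|\ge r),\qquad
 \lim_{r\to\infty}\ \sup_{[-r/4,r/4]}|\widehat\varphi-1|=0 .
\end{equation}

Consider $U=\int\varphi(t)\cC(t)\,dt$ on $L^2(B)$. For $f\in L^2(B)$, both $Uf$ and $\cC(\tau)f$ are supported in $D$. The identity $\cC(t)=2\cC(t+\tau)\cC(\tau)-\cC(t+2\tau)$ and integration by parts give
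\[
 Uf=2U_1\cC(\tau)f-U_2f,\qquad
 U_m=-\int\varphi'(t-m\tau)\,\one_D\cS(t)\one_D\,dt .
\]
The functions $\varphi'(\cdot-m\tau)$, $m=1,2$, belong to $C_c^\infty(0,\infty)$. Their transforms have modulus $|k|e^{m\tau\Im k}|\widehat\varphi(k)|$. By~\eqref{eq:err} and~\eqref{eq:phi}, there are linear maps $\widetilde U:L^2(B)\to\cR_r$ with $\|U-\widetilde U\|\to0$ as $j\to\infty$.

Let $\cC_0$ and $U_0$ be the analogues of $\cC$ and $U$ for $V=0$. Duhamel's formula gives $\|\cC(t)-\cC_0(t)\|\le C_Vt^2$ for $|t|\le1$. Since $|\varphi(t)|\le1/(\pi|t|)$, we get $\|U-U_0\|\le C_V\tau^2$. We take $\tau$ so small that this is at most $1/4$.

The operator $U_0$ is the Fourier multiplier $\widehat\varphi(|\xi|)$. Let $Y_r$ be the span of the Dirichlet eigenfunctions of $-\Delta$ in $B$ with eigenvalues at most $(r/8)^2$. For $f\in Y_r$ we have $\|\nabla f\|\le(r/8)\|f\|$. So at least three quarters of the squared norm of its Fourier transform lie in $|\xi|\le r/4$. By~\eqref{eq:phi},
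\[
 \|\widetilde Uf\|\ge\Bigl(\frac{\sqrt3}2-\frac14-o(1)\Bigr)\|f\|,\qquad f\in Y_r .
\]
Thus $\widetilde U$ is injective on $Y_r$ for large $j$. By Weyl's law, $n_V(r_j)\ge\dim Y_{r_j}=(c_d|B|+o(1))r_j^d$. Since $n_V$ is nondecreasing and $r_{j+1}/r_j\to1$, the same lower bound holds for all large $r$. Letting $B$ exhaust $D$ proves (ii).
\end{proof}

\begin{remark}\label{rem:count}
By~\eqref{eq:Zw} and Theorem~\ref{th:odd}(ii), $n_{V_\omega}(r)$ is almost surely comparable to $r^d$. For generic potentials, T.~Christiansen and P.D.~Hislop~\cite{CH05} proved the weaker relation $\limsup\log n_V(r)/\log r=d$. Exact asymptotics were obtained by Zworski~\cite{Zw89b} for radial potentials with a jump at the boundary, and by T.-C.~Dinh and D.-V.~Vu~\cite{DV14} for generic bounded potentials on a ball. Sj\"ostrand~\cite{Sj14} proved a semiclassical Weyl law near the real axis for random potentials on smooth strictly convex domains. Theorem~\ref{th:odd}(ii) does not give asymptotics. On the other hand, it holds for every Lipschitz $D$ and every $V_0$, and it includes potentials that are smooth on all of $\bR^d$.
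\end{remark}

\end{document}
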